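\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{Optimal one-sided epsilon-approximants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\veps}{\varepsilon}
\newcommand*{\eqdef}{\stackrel{\text{\tiny{def}}}{=}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\maketitle

\begin{abstract}
A multiset $A\subset\R^d$ is a \emph{one-sided $\veps$-approximant} for a finite set $P\subset\R^d$ if every convex set that contains an $\alpha$-fraction of $P$ contains at least an $(\alpha-\veps)$-fraction of $A$. Bukh and Nivasch proved that the size of $A$ can be bounded in terms of $\veps$ and $d$ alone, by a tower of exponentials of height~$d$.

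We show that $O_d(\veps^{-d})$ points always suffice, and that for some sets $P$ this many are necessary.
\end{abstract}

\section{Introduction}\label{sec_intro}

Many arguments in combinatorial geometry begin by replacing a large point set with a small one that a given family of test sets cannot tell apart from it. This paper determines how small the replacement can be when the test sets are all the convex sets and errors count in one direction only.

For a finite nonempty multiset $P\subset\R^d$, write $\mu_P(C)\eqdef\abs{P\cap C}/\abs{P}$. Points are always counted with multiplicity. Vapnik and Chervonenkis \cite{VC} showed that, for every family of test sets of finite VC dimension, there is a set $A$ of size independent of $\abs{P}$ such that $\abs{\mu_P(C)-\mu_A(C)}\leq\veps$ for all test sets~$C$. For convex sets there is no such result, even if $A$ may use points outside of $P$; see \cite[Proposition~1]{BN}. On the other hand, Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK} proved that every $P$ has a \emph{weak $\veps$-net} of bounded size, that is, a set that meets every convex $C$ with $\mu_P(C)>\veps$.

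Bukh and Nivasch \cite{BN} introduced an intermediate notion. They call a multiset $A\subset\R^d$ a \emph{one-sided $\veps$-approximant} for $P$ if
\[
  \mu_P(C)-\mu_A(C)\leq\veps\qquad\text{for all convex }C\subset\R^d.
\]
Let $g(\veps,d)$ be the least number such that every finite $P\subset\R^d$ has a one-sided $\veps$-approximant of size at most $g(\veps,d)$. The main theorem of \cite{BN} is that
\[
  g(\veps,d)\leq\tw_d\bigl(\veps^{-c}\bigr)
\]
for some $c=c(d)$, where $\tw_1(x)=x$ and $\tw_{i+1}(x)=2^{\tw_i(x)}$. Improving this bound is the first problem posed there, and we know of no subsequent improvement.

The known lower bounds are inherited from other problems. A one-sided approximant is a weak net. Hence, the bound $\Omega(\veps^{-1}\log^{d-1}\veps^{-1})$ of Bukh, Matou\v{s}ek and Nivasch \cite{BMN} applies to it, and so does the recent bound $\Omega(\veps^{-\gamma_d})$ of Bhore, Browne and Zheng \cite{BBZ}, in which $d\geq 3$ and $\gamma_d=\sqrt{d/2}+O(1)$. A one-sided approximant is also a two-sided approximant for halfspaces, so Alexander's discrepancy bound \cite{Alexander} yields $\Omega(\veps^{-2d/(d+1)})$.

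On the line it is easy to see that $g(\veps,1)$ is of order $1/\veps$. Our main result gives the order of $g$ in all the other dimensions.

\begin{theorem}\label{thm_main}
For each $d\geq 2$ there are constants $c_d,C_d>0$ such that
\[
  c_d\,\veps^{-d}\leq g(\veps,d)\leq C_d\,\veps^{-d}\qquad\text{for all }\veps\in(0,1].
\]
\end{theorem}

Both inequalities hold in a slightly stronger form. In the upper bound the size of the approximant can be prescribed, and the lower bound survives if the points of the approximant are given arbitrary weights.

\begin{theorem}\label{thm_upper}
Let $d\geq 2$. For every finite nonempty multiset $P\subset\R^d$ and every integer $N\geq 1$ there is a multiset $A\subset\R^d$ of exactly $N$ points such that $\mu_P(C)-\mu_A(C)\leq O_d(N^{-1/d})$ for all convex sets~$C$.
\end{theorem}

\begin{theorem}\label{thm_lower}
Let $d\geq 2$ and $0<\veps\leq 1/(7d+7)$. There is a finite set $P\subset\R^d$ with $\abs{P}=\Omega_d(\veps^{-d})$ that has the following property. If a finitely supported probability measure $\nu$ satisfies $\mu_P(C)-\nu(C)\leq\veps$ for all convex sets $C$, then the support of $\nu$ contains more than $\abs{P}/(2d+2)$ points of~$P$.
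\end{theorem}

Rubin \cite{Rubin_plane,Rubin_high} constructed weak $\veps$-nets of size $O(\veps^{-\rho_d})$ with $\rho_d<d$, for every $d\geq 2$. So, in each of these dimensions, one-sided approximants are larger than weak nets by a power of~$1/\veps$ in the worst case.

From now on $d\geq 2$ is fixed, and the constants in the asymptotic notation depend on $d$ only. Logarithms are natural.

\section{Outline of the proof and of the paper}\label{sec_outline}

The argument in \cite{BN} rests on a regularity lemma and a geometric Ramsey theorem. We use neither. Instead, we represent each subset $T\subset P$ by a random sample $Z$, obtained by drawing $N$ random points of $P$ and keeping those that fall in~$T$. Let $K(Z)$ be the convex hull of the sample. The proof of Theorem~\ref{thm_upper} has three steps:
\begin{enumerate}
\item We show that, if $T$ is itself random, with an arbitrary distribution, then some point lies in $K(Z)$ with probability at least
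\[
  \E\,\mu_P(T)+I(T;Z)/N-O(N^{-1/d}),
\]
where $I(T;Z)$ is the mutual information between the set and its sample.

\item The minimax theorem turns this into a probability measure $\nu$ on $\R^d$ and a distribution $Q$ on samples. For each $T$, the measure $\nu$ gives $K(Z)$ the mass $\mu_P(T)-O(N^{-1/d})$ on average, and in addition a \emph{surplus} that measures how far the distribution of $Z$ is from~$Q$.

\item We round $\nu$ to a multiset of $N$ points, merging two points at a time. The rounding is tailored to~$Q$. For sets $T$ whose samples are far from $Q$ it might make a large error, but the surplus pays for exactly that error.
\end{enumerate}

Section~\ref{sec_geometric} collects the geometric tools. The rounding of step~3 is described in Section~\ref{sec_merging}. It follows the reweighting method of Chazelle and Welzl \cite{CW} and the repeated halving of Matou\v{s}ek, Welzl and Wernisch \cite{MWW}.

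Step~1 occupies Section~\ref{sec_samples}. Its main tool is the fractional Helly theorem, which we apply inside a hyperplane; this is why the exponent is $d$ rather than $d+1$.

In Section~\ref{sec_construction} we carry out step~2 and finish the proof. The idea of following the fractional Helly theorem by duality is due to Alon and Kleitman \cite{AK}. The distribution $Q$ arises as in the redundancy--capacity theorem of universal coding \cite[Chapter~13]{CT}, and it is used like a prior in the PAC-Bayesian bounds of McAllester \cite{McAllester}.

Theorem~\ref{thm_lower} is proved in Section~\ref{sec_lower}, which can be read independently of the rest. We list some remaining questions in Section~\ref{sec_remarks}.

\section{Geometric preliminaries}\label{sec_geometric}

The \emph{height} of a point is its last coordinate. A \emph{halfspace} may be open or closed, and we regard $\emptyset$ and $\R^d$ as halfspaces too. A \emph{lower halfspace} consists of all the points of height less than $h$, for some $h\in\R\cup\{\infty\}$. Convex sets may be empty. All our random objects take only finitely many values.

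\subsection{Intersections of convex sets}

We start with a standard separation property.

\begin{lemma}\label{lem_separation}
Let $P\subset\R^d$ be finite, let $K^1,\dotsc,K^d$ be compact convex sets, and let $L$ be a convex set disjoint from $K^1\cap\dotsb\cap K^d$. Then there are halfspaces $H_1,\dotsc,H_d$ that cover $P\cap L$ and satisfy $H_i\cap K^i=\emptyset$ for all~$i$.
\end{lemma}
\begin{proof}
Put $K^0\eqdef\conv(P\cap L)$. For $i=1,\dotsc,d$ in turn, the set $K^i$ is disjoint from the compact convex set
$K^0\cap G_1\cap\dotsb\cap G_{i-1}\cap K^{i+1}\cap\dotsb\cap K^d$,
and so we can choose a closed halfspace $G_i\supset K^i$ that is disjoint from it as well. At the end $K^0\cap G_1\cap\dotsb\cap G_d=\emptyset$. Take $H_i\eqdef\R^d\setminus G_i$.
\end{proof}

The next lemma is a well-known consequence of Helly's theorem; see \cite[Section~8.1]{Matousek}.

\begin{lemma}\label{lem_lex}
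If finitely many compact convex sets in $\R^d$ have a common point, then the lexicographic minimum of their intersection is also the lexicographic minimum of the intersection of some at most $d$ of them.
\end{lemma}

We need the sharp fractional Helly theorem of Kalai \cite{Kalai} and Eckhoff \cite{Eckhoff}. In dimension $d-1$ it implies the following: if each point of $\R^{d-1}$ is missed by at least $m$ members of a finite list of compact convex sets, then at least $\binom{m}{d}$ of the $d$-element sublists have empty intersection. (Empty members do no harm, as they can be replaced by distinct faraway points.) We use it in a weighted form.

\begin{lemma}\label{lem_helly}
Let $K$ be a random compact convex set in $\R^{d-1}$, and let $\mathcal{E}$ be an event. Suppose that $\Pr[\mathcal{E}\text{ and }x\notin K]\geq u\geq 0$ for all $x\in\R^{d-1}$. If $(K^1,\mathcal{E}^1),\dotsc,(K^d,\mathcal{E}^d)$ are independent copies of $(K,\mathcal{E})$, then
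\[
  \Pr\bigl[\mathcal{E}^1,\dotsc,\mathcal{E}^d\text{ all hold, and }K^1\cap\dotsb\cap K^d=\emptyset\bigr]\geq u^d.
\]
\end{lemma}
\begin{proof}
Make a list in which each value $F$ of $K$ appears $\lceil n\Pr[\mathcal{E}\text{ and }K=F]\rceil$ times. Apply the theorem with $m=\lceil un\rceil$, divide by $\binom{n}{d}$, and let $n\to\infty$.
\end{proof}

\subsection{Halfspaces missed by a sample}

The $\veps$-net theorem of Haussler and Welzl \cite{HW}, specialized to halfspaces, says the following. If $k\geq 1$ points are drawn independently from a probability measure on $\R^d$, then the probability that they all miss some halfspace of measure at least $\eta$ is $O(k^{d+1}2^{-\eta k/2})$. Used directly, it would cost us a factor of $\log k$. The following local version avoids this.

\begin{lemma}\label{lem_net}
Let $\mu$ be a finitely supported probability measure on $\R^d$, let $D\subset\R^d$, and let $0<\lambda\leq 1$. Draw $s\geq 1$ points independently from $\mu$, and call a halfspace \emph{empty} if it contains none of the drawn points that lie in~$D$. Let $\xi$ be the maximum of
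\[
  \mu(D\cap L\cap H)-\lambda\mu(D\cap L)
\]
over all lower halfspaces $L$ and all empty halfspaces~$H$. Then $\E\,\xi=O\bigl(\log(2/\lambda)/s\bigr)$.
\end{lemma}
\begin{proof}
First fix $L$ and $y>0$, and put $w\eqdef\mu(D\cap L)$. We claim that
\begin{equation}\label{eq_fixedL}
  \Pr\bigl[s\mu(D\cap L\cap H)\geq y\text{ for some empty }H\bigr]=O\bigl((1+sw)^{d+1}e^{-y/8}\bigr).
\end{equation}
We may assume that $y\leq sw$, for otherwise the event is impossible. By Chernoff's bound, the probability that fewer than $sw/2$ draws land in $D\cap L$ is at most $e^{-sw/8}\leq e^{-y/8}$. If at least that many do, then the first $k=\lceil sw/2\rceil$ of them are independent draws from $\mu$ conditioned on $D\cap L$. The $\veps$-net theorem with $\eta=y/(sw)$ now gives \eqref{eq_fixedL}, because $2^{-\eta k/2}\leq 2^{-y/4}\leq e^{-y/8}$.

Next, sort the lower halfspaces into classes $j=0,1,\dotsc$ according to the condition $2^j\leq 1+s\mu(D\cap L)<2^{j+1}$. In each nonempty class pick a member $L_j$ that maximizes $\mu(D\cap L)$. Lower halfspaces are nested. Hence, if $s\xi\geq y>0$, then for some $j$ and some empty $H$ we have $s\mu(D\cap L_j\cap H)\geq y+\lambda(2^j-1)$. By \eqref{eq_fixedL},
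\[
  \Pr[s\xi\geq y]=O\Bigl(e^{-y/8}\sum_{j\geq 0}2^{j(d+1)}e^{-\lambda 2^j/8}\Bigr)=O\bigl(\lambda^{-(d+1)}e^{-y/8}\bigr).
\]
Integrating the smaller of this bound and $1$ over $y>0$ gives the lemma.
\end{proof}

\section{Merging points}\label{sec_merging}

Our first lemma says that among $n$ points there are two that a single point can usually stand in for. It plays the role of the short edge lemma in the construction of spanning trees with low crossing number \cite{CW}. The bound on $\E\,\varphi_i$ in its proof is the sampling lemma of Clarkson \cite{Clarkson} and of G\"artner and Welzl \cite{GW}.

\begin{lemma}\label{lem_pair}
Let $K$ be a random compact convex set in $\R^d$, and let $p_1,\dotsc,p_n$ be $n\geq 2$ points, not necessarily distinct. Then there are indices $i\neq j$ and a point $x$ such that
\[
  \Pr\bigl[K\cap\{p_i,p_j\}\neq\emptyset\text{ and }x\notin K\bigr]=O(n^{-1/d}).
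\]
\end{lemma}
\begin{proof}
Let $m\eqdef\lfloor(n/3)^{1/d}\rfloor-1$. We may assume that $m\geq 1$, since the statement is trivial for bounded~$n$. Fix a closed ball $B$ that contains all the $p_i$ and all the values of~$K$. Let $K_1,\dotsc,K_m$ be independent copies of $K$, also independent of~$K$. Let $x_i$ be the lexicographic minimum of the intersection of $B$ with those $K_l$ that contain~$p_i$. Put
\[
  \varphi_i\eqdef\Pr\bigl[p_i\in K\text{ and }x_i\notin K\bigm| K_1,\dotsc,K_m\bigr].
\]

Consider the point that is defined like $x_i$, but from the longer list $K_1,\dotsc,K_m,K$. If $p_i\in K$ and $x_i\notin K$, then deleting $K$ from the list changes that point. By Lemma~\ref{lem_lex}, at most $d$ of the $m+1$ members of the list have this property. So, by symmetry, $\E\,\varphi_i\leq d/(m+1)$.

Fix an outcome of $K_1,\dotsc,K_m$ for which $\sum_i\varphi_i\leq nd/(m+1)$. At least $n/2$ indices $i$ satisfy $\varphi_i\leq 2d/(m+1)$. By Lemma~\ref{lem_lex} again, each $x_i$ is determined by at most $d$ of the sets $K_l$, and so there are at most $(m+1)^d\leq n/3$ distinct points among the~$x_i$. Hence, two of the said indices, $i$ and $j$, have $x_i=x_j$. For this point the probability in the lemma is at most $\varphi_i+\varphi_j\leq 4d/(m+1)$.
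\end{proof}

Repeated merging turns any measure into $N$ points of equal weight.

\begin{lemma}\label{lem_rounding}
Let $K$ be a random compact convex set in $\R^d$, let $\nu$ be a finitely supported probability measure on $\R^d$, and let $N\geq 1$. Then there is a multiset $A$ of $N$ points such that
\[
  \log\E\exp\bigl(N\nu(K)-\abs{A\cap K}\bigr)=O(N^{1-1/d}).
\]
\end{lemma}
\begin{proof}
For a probability measure $\sigma$ define
\[
  \Phi(\sigma)\eqdef\E\exp\bigl(N\nu(K)-N\sigma(K)\bigr).
\]
If $k$ is large, then there is a multiset of $2^kN$ points whose normalized counting measure $\sigma$ differs from $\nu$ by at most $1/N$ on every set. For it, $\log\Phi(\sigma)\leq 1$. We shall halve this multiset $k$ times.

Suppose that $\sigma$ consists of $M$ points of mass $1/M$ each, where $M\geq 2N$ is even. We merge them in $M/2$ moves. Before a move there are $n$ points that have not yet been merged, where $n=M,M-2,\dotsc,2$. Reweight the distribution of $K$ by the density $\exp(N\nu(K)-N\sigma(K))/\Phi(\sigma)$, where $\sigma$ is the current measure. Apply Lemma~\ref{lem_pair} to the reweighted distribution and to the $n$ unmerged points. Replace the resulting points $p_i,p_j$ by the point $x$, and give it mass~$2/M$.

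The move decreases $\sigma(K)$ only if $K$ meets $\{p_i,p_j\}$ and misses $x$, and then by at most $2/M$. So, it multiplies $\Phi(\sigma)$ by at most
\[
  1+\bigl(e^{2N/M}-1\bigr)\cdot O(n^{-1/d})=1+O\bigl(NM^{-1}n^{-1/d}\bigr).
\]
As $\sum_{n\leq M}n^{-1/d}\leq 2M^{1-1/d}$, the $M/2$ moves together increase $\log\Phi$ by $O(NM^{-1/d})$. They leave us with $M/2$ points of equal mass. Summing over $M=2^kN,\dotsc,4N,2N$, we obtain a total increase of $O(N^{1-1/d})$.
\end{proof}

\section{Samples from a random set}\label{sec_samples}

In this section $\mu$ is a probability measure with finite support $P\subset\R^d$, and $N\geq 1$ is an integer. Let $X_1,\dotsc,X_N$ be independent \emph{draws} from~$\mu$. The \emph{sample} of a set $T\subset P$ is the sequence $Z=(Z_1,\dotsc,Z_N)$ given by
\[
  Z_j\eqdef\begin{cases}X_j&\text{if }X_j\in T,\\ *&\text{otherwise},\end{cases}
\]
where $*$ is a \emph{blank} symbol. We write $Z_{\leq s}\eqdef(Z_1,\dotsc,Z_s)$. The convex hull of the non-blank entries of a sequence $z$ is denoted by~$K(z)$.

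We use the basic properties of the entropy $\Ent$ and of the mutual information $I$, for which we refer to \cite[Chapter~2]{CT}. Our goal is the following inequality.

\begin{proposition}\label{prop_key}
Let $T$ be a random subset of $P$ that is independent of the draws, and let $Z$ be its sample. Then
\[
  \max_{x\in\R^d}\Pr[x\in K(Z)]\geq\E\,\mu(T)+\frac{I(T;Z)}{N}-O(N^{-1/d}).
\]
\end{proposition}

Denote the left side by $\beta$. For $0\leq s\leq N$ and $0<r\leq 1$, define
\[
  \theta_s(p)\eqdef\Pr[p\in T\mid Z_{\leq s}],\qquad U_{s,r}\eqdef\{p\in P:\theta_s(p)\geq r\}.
\]
Thus, $U_{s,r}$ consists of the points that are still plausible members of $T$ after $s$ entries of the sample have been seen. We shall bound $\E\,\mu(U_{s,r})$ in terms of $\beta$, and then bound $I(T;Z)$ in terms of~$\E\,\mu(U_{s,r})$.

\subsection{Plausible points}

Fix $s\geq 1$ and~$r$. Take $d$ independent copies of the whole experiment, including the choice of~$T$. Let $T^i$, $\theta^i$, $U^i$ and $K^i$ stand for $T$, $\theta_s$, $U_{s,r}$ and $K(Z_{\leq s})$ in the $i$-th copy. Let $L$ be the set of points that are strictly lower than every point of $K^1\cap\dotsb\cap K^d$. It is a lower halfspace, equal to $\R^d$ if the intersection is empty.

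\begin{lemma}\label{lem_below}
We have $\displaystyle\E\,\mu(U^1\cap\dotsb\cap U^d\cap L)=O\Bigl(\frac{\log(2/r)}{rs}\Bigr)$.
\end{lemma}
\begin{proof}
Let $\mathcal{Z}$ be the collection of the $d$ sequences $Z_{\leq s}$. By Lemma~\ref{lem_separation} there are halfspaces $H_1,\dotsc,H_d$ that cover $P\cap L$ and satisfy $H_i\cap K^i=\emptyset$. We choose them as functions of~$\mathcal{Z}$. The objects $L$, $\theta^i$ and $U^i$ are functions of $\mathcal{Z}$ too. Conditionally on $\mathcal{Z}$, the sets $T^1,\dotsc,T^d$ are independent, and $\Pr[p\in T^i\mid\mathcal{Z}]=\theta^i(p)$.

Suppose that $D\subset T^i$ is a random set that is independent of the draws of the $i$-th copy. Each of the first $s$ draws that lies in $D$ belongs to $K^i$, and hence not to~$H_i$. So, Lemma~\ref{lem_net}, applied conditionally on $D$, shows that
\begin{equation}\label{eq_D}
  \E\,\mu(D\cap L\cap H_i)\leq\lambda\,\E\,\mu(D\cap L)+O\bigl(\log(2/\lambda)/s\bigr)
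\end{equation}
for every $\lambda\in(0,1]$. We use this inequality twice.

First, take $D=T^1\cap\dotsb\cap T^d$ and $\lambda=1/(2d)$, and put $w\eqdef\E\,\mu(D\cap L)$. The $H_i$ cover $D\cap L$, so summing \eqref{eq_D} over $i$ gives $w\leq w/2+O(1/s)$. Therefore,
\begin{equation}\label{eq_w}
  w=\E\sum_{p\in P\cap L}\mu(p)\,\theta^1(p)\dotsm\theta^d(p)=O(1/s).
\end{equation}

Second, fix $i$ and put $W\eqdef\bigcap_{j\neq i}U^j$. This set depends only on the other copies, so we may take $D=T^i\cap W$. On $W$ we have $\prod_{j\neq i}\theta^j\geq r^{d-1}$, whence
\[
  \E\,\mu(D\cap L)=\E\sum_{p\in W\cap L}\mu(p)\,\theta^i(p)\leq r^{-(d-1)}w.
\]
By \eqref{eq_w}, and by \eqref{eq_D} with $\lambda=r^{d-1}$, we conclude that
\begin{align*}
  r\,\E\,\mu(U^i\cap W\cap L\cap H_i)&\leq\E\sum_{p\in W\cap L\cap H_i}\mu(p)\,\theta^i(p)\\
  &=\E\,\mu(D\cap L\cap H_i)=O\bigl(\log(2/r)/s\bigr).
\end{align*}
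Since $U^i\cap W=U^1\cap\dotsb\cap U^d$, summing over $i$ completes the proof.
\end{proof}

\begin{corollary}\label{cor_plausible}
For $1\leq s\leq N$ and $0<r\leq 1$ we have
\[
  \E\,\mu(U_{s,r})\leq\beta+O\biggl(\Bigl(\frac{\log(2/r)}{rs}\Bigr)^{1/d}\biggr).
\]
\end{corollary}
\begin{proof}
For $p\in P$, let $\Pi_p$ be the hyperplane of all the points that have the same height as $p$, and let
\[
  u_p\eqdef\min_{x\in\Pi_p}\Pr\bigl[p\in U_{s,r}\text{ and }x\notin K(Z_{\leq s})\bigr].
\]
As $K(Z_{\leq s})\subset K(Z)$, we have $\Pr[p\in U_{s,r}]\leq\beta+u_p$. Lemma~\ref{lem_helly}, applied inside $\Pi_p$, gives
\[
  u_p^d\leq\Pr\bigl[p\in U^1\cap\dotsb\cap U^d\text{ and }\Pi_p\cap K^1\cap\dotsb\cap K^d=\emptyset\bigr].
\]
A convex set that misses $\Pi_p$ lies entirely on one side of it. Hence, in the last event $p\in L\cup L'$, where $L'$ is the set of points strictly higher than every point of $K^1\cap\dotsb\cap K^d$. By symmetry, Lemma~\ref{lem_below} holds for $L'$ as well as for~$L$. It follows that $\sum_p\mu(p)u_p^d=O\bigl(\log(2/r)/(rs)\bigr)$. By Jensen's inequality, $\sum_p\mu(p)u_p$ is at most the $d$-th root of this sum.
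\end{proof}

\subsection{The information in a sample}

With the convention $0\log(1/0)=0$, define
\[
  \ell_s\eqdef\E\sum_{p\in P}\mu(p)\,\theta_s(p)\log\frac{1}{\theta_s(p)}.
\]
The next lemma is a discrete analogue of a known relation between information and estimation in Poisson channels \cite{GSV}.

\begin{lemma}\label{lem_information}
We have $I(T;Z)\leq\ell_0+\dotsb+\ell_{N-1}+\log(N+1)$.
\end{lemma}
\begin{proof}
By the chain rule, $I(T;Z)=\sum_{s=0}^{N-1}I(T;Z_{s+1}\mid Z_{\leq s})$. Given $T$ and $Z_{\leq s}$, the entry $Z_{s+1}$ equals each $p\in T$ with probability $\mu(p)$, and is blank with probability $1-\mu(T)$. Given only $Z_{\leq s}$, it equals each $p\in P$ with probability $\mu(p)\theta_s(p)$, and is blank with probability $1-a_s$, where $a_s\eqdef\E[\mu(T)\mid Z_{\leq s}]$. Hence,
\[
  I(T;Z_{s+1}\mid Z_{\leq s})=\ell_s+\delta_s,\qquad\text{where }\delta_s\eqdef\E\Bigl[(1-\mu(T))\log\frac{1-\mu(T)}{1-a_s}\Bigr].
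\]

It remains to bound $\sum\delta_s$. Let $b_j$ be the indicator of the event $Z_j=*$. The same computation, followed by Jensen's inequality, gives
\[
  I(T;b_{s+1}\mid Z_{\leq s})=\E\Bigl[\mu(T)\log\frac{\mu(T)}{a_s}\Bigr]+\delta_s\geq\delta_s.
\]
Given $T$, the variable $b_{s+1}$ is independent of $Z_{\leq s}$, of which $b_1,\dotsc,b_s$ are functions. So,
\begin{align*}
  I(T;b_{s+1}\mid Z_{\leq s})&=\Ent(b_{s+1}\mid Z_{\leq s})-\Ent(b_{s+1}\mid T)\\
  &\leq\Ent(b_{s+1}\mid b_1,\dotsc,b_s)-\Ent(b_{s+1}\mid T)=I(T;b_{s+1}\mid b_1,\dotsc,b_s).
\end{align*}
Thus $\sum\delta_s\leq I(T;b_1,\dotsc,b_N)$. Given $T$ and the number of blanks, the positions of the blanks are uniformly distributed. Therefore, the last quantity equals $I(T;b_1+\dotsb+b_N)$, which is at most $\log(N+1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_key}]
Let $\alpha\eqdef\E\,\mu(T)$, and note that $\E\sum_p\mu(p)\theta_s(p)=\alpha$ for every~$s$. From the identity $\theta+\theta\log(1/\theta)=\int_0^\theta\log(1/r)\,dr$ we obtain
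\[
  \alpha+\ell_s=\int_0^1\log(1/r)\,\E\,\mu(U_{s,r})\,dr.
\]
We have $\int_0^1\log(1/r)\,dr=1$. Furthermore, $\int_0^1\log(1/r)\bigl(\log(2/r)/r\bigr)^{1/d}\,dr$ converges, because $d\geq 2$. Hence, $\alpha+\ell_0\leq 1$, and Corollary~\ref{cor_plausible} gives $\alpha+\ell_s\leq\beta+O(s^{-1/d})$ for $s\geq 1$. Summing over $s$ and using Lemma~\ref{lem_information}, we arrive at
\[
  N\alpha+I(T;Z)\leq N\beta+O(N^{1-1/d})+\log(N+1)=N\beta+O(N^{1-1/d}).\qedhere
\]
\end{proof}

\section{Construction of the approximants}\label{sec_construction}

We now prove Theorem~\ref{thm_upper}. Let $\mu\eqdef\mu_P$, and from here on let $P$ denote the support of~$\mu$. For $T\subset P$, let $\Lambda_T$ be the distribution of the sample of $T$; it is a distribution on the finite set $\Omega\eqdef(P\cup\{*\})^N$.

Recall that the \emph{relative entropy} of a distribution $\Lambda$ with respect to a strictly positive distribution $Q$ is $\KL(\Lambda\,\|\,Q)\eqdef\sum_z\Lambda(z)\log\bigl(\Lambda(z)/Q(z)\bigr)$. It is convex in~$Q$. Jensen's inequality shows that every function $f\colon\Omega\to\R$ satisfies
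\begin{equation}\label{eq_change}
  \E_{z\sim\Lambda}f(z)\leq\KL(\Lambda\,\|\,Q)+\log\E_{z\sim Q}\,e^{f(z)}.
\end{equation}

\begin{lemma}\label{lem_minimax}
There are a finitely supported probability measure $\nu$ on $\R^d$ and a strictly positive distribution $Q$ on $\Omega$ such that, for every $T\subset P$,
\[
  \E_{z\sim\Lambda_T}\,\nu(K(z))\geq\mu(T)+\frac{\KL(\Lambda_T\,\|\,Q)}{N}-O(N^{-1/d}).
\]
\end{lemma}
\begin{proof}
Call two points of $\R^d$ equivalent if they belong to the same sets $K(z)$, $z\in\Omega$. Let $V$ be a finite set that contains a point of each equivalence class. For distributions $\pi$ on the subsets of $P$, $\nu$ on $V$, and $Q>0$ on $\Omega$, put
\[
  F(\pi;\nu,Q)\eqdef\sum_{T\subset P}\pi(T)\Bigl(\mu(T)+\frac{\KL(\Lambda_T\,\|\,Q)}{N}-\E_{z\sim\Lambda_T}\,\nu(K(z))\Bigr).
\]
This function is continuous. It is linear in $\pi$, which ranges over a compact convex set, and convex in $(\nu,Q)$, which ranges over a convex set. By Sion's minimax theorem \cite{Sion},
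\[
  \inf_{\nu,Q}\max_\pi F=\max_\pi\inf_{\nu,Q}F.
\]

Fix $\pi$, let $T$ have distribution $\pi$, and let $Z$ be the sample of~$T$. As $Q$ tends to the distribution of $Z$, the sum $\sum_T\pi(T)\KL(\Lambda_T\,\|\,Q)$ tends to $I(T;Z)$. Let $\nu$ be concentrated at a point of $V$ that attains the maximum in Proposition~\ref{prop_key}. That proposition then says that $\inf_{\nu,Q}F\leq O(N^{-1/d})$, uniformly in~$\pi$. Hence, some pair $(\nu,Q)$ satisfies $F(\pi;\nu,Q)\leq O(N^{-1/d})$ for all $\pi$, and in particular for those concentrated on a single set~$T$.
\end{proof}

Take $\nu$ and $Q$ from Lemma~\ref{lem_minimax}. Let $A$ be the multiset of $N$ points that Lemma~\ref{lem_rounding} provides for the measure $\nu$ and the random set $K(z)$, where $z\sim Q$.

Let $C$ be any convex set, and put $T\eqdef P\cap C$. By \eqref{eq_change} with $f(z)=N\nu(K(z))-\abs{A\cap K(z)}$,
\[
  \E_{z\sim\Lambda_T}\bigl[N\nu(K(z))-\abs{A\cap K(z)}\bigr]\leq\KL(\Lambda_T\,\|\,Q)+O(N^{1-1/d}).
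\]
Every sample $z$ of $T$ satisfies $K(z)\subset C$. Therefore,
\begin{align*}
  \abs{A\cap C}&\geq\E_{z\sim\Lambda_T}\abs{A\cap K(z)}\\
  &\geq N\,\E_{z\sim\Lambda_T}\,\nu(K(z))-\KL(\Lambda_T\,\|\,Q)-O(N^{1-1/d})\\
  &\geq N\mu(C)-O(N^{1-1/d}),
\end{align*}
where the last step is Lemma~\ref{lem_minimax}. Dividing by $N$, we obtain Theorem~\ref{thm_upper}. The upper bound in Theorem~\ref{thm_main} follows by taking $N$ to be a large enough multiple of~$\lceil\veps^{-d}\rceil$.

\section{A curved lattice}\label{sec_lower}

In this section we prove Theorem~\ref{thm_lower}. The set $P$ is a lattice cut out by $d+1$ families of strictly convex surfaces. On average over the convex sets that these surfaces bound, a lattice point is covered more often than any other point. On the other hand, any lattice points that the approximant uses can be deleted from the surfaces without destroying convexity. Exploiting points in convex position in this way goes back to Schmidt's work on the discrepancy of convex sets \cite{Schmidt}. Curved grids of a different kind appear in \cite{BBZ}.

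Let $v_0,\dotsc,v_d$ be unit vectors that form a regular simplex centered at the origin. They satisfy $\sum_i v_i=0$ and $\sum_i\langle v_i,x\rangle^2=\frac{d+1}{d}\|x\|^2$. Hence, the functions
\[
  f_i(x)\eqdef\langle v_i,x\rangle+\|x\|^2-d\langle v_i,x\rangle^2,\qquad i=0,\dotsc,d,
\]
satisfy
\begin{equation}\label{eq_sumzero}
  f_0+f_1+\dotsb+f_d=0.
\end{equation}
At the origin, $f_i$ vanishes, its gradient is $v_i$, and the Hessian of $e^{2df_i}$ is
\[
  2d\bigl(2\,\mathrm{Id}-2d\,v_iv_i^{\mathsf T}+2d\,v_iv_i^{\mathsf T}\bigr)=4d\,\mathrm{Id}.
\]
The vectors $v_1,\dotsc,v_d$ are linearly independent. So, there is an open ball $B$ around the origin, depending only on $d$, such that:
\begin{enumerate}
\item\label{pt_convex} each function $e^{2df_i}$ is strictly convex on $B$;
\item\label{pt_small} $\abs{f_i}<1$ on $B$ for each $i$;
\item\label{pt_diffeo} the map $(f_1,\dotsc,f_d)$ takes $B$ bijectively onto a neighborhood of the origin.
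\end{enumerate}
Let $m\eqdef\lfloor 1/((7d+7)\veps)\rfloor\geq 1$, and define
\[
  P\eqdef\{x\in B:mf_i(x)\in\Z\text{ for }i=0,\dotsc,d\}.
\]
By \eqref{eq_sumzero}, the condition for $i=0$ follows from the others. Hence, by properties \ref{pt_small} and~\ref{pt_diffeo}, the set $P$ is finite and $\abs{P}=\Omega(m^d)=\Omega(\veps^{-d})$.

Suppose that $\nu$ is a finitely supported probability measure whose support contains at most $\abs{P}/(2d+2)$ points of~$P$. Let $P'$ be the set of the remaining points of~$P$. For $0\leq i\leq d$ and for integers $-m\leq k\leq m$, put
\[
  C_{i,k}\eqdef\{x\in B:mf_i(x)<k\}\cup\{x\in P':mf_i(x)=k\}.
\]
By property~\ref{pt_convex}, the open segment between two distinct points of $C_{i,k}$ lies in the first set of this union. Thus $C_{i,k}$ is convex.

Let $\kappa(x)$ be the number of pairs $(i,k)$ with $x\in C_{i,k}$. Outside of $B$ we have $\kappa=0$. For $x\in B$, the number of pairs with $mf_i(x)<k$ is
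\[
  \sum_{i=0}^d\bigl(m-\lfloor mf_i(x)\rfloor\bigr)=(d+1)m+\sum_{i=0}^d\bigl(mf_i(x)-\lfloor mf_i(x)\rfloor\bigr),
\]
by property~\ref{pt_small} and \eqref{eq_sumzero}. The last sum is an integer smaller than $d+1$, and it vanishes for $x\in P$. Consequently,
\begin{alignat*}{2}
  \kappa(x)&=(d+1)m+d+1&\qquad&\text{if }x\in P',\\
  \kappa(x)&=(d+1)m&&\text{if }x\in P\setminus P',\\
  \kappa(x)&\leq(d+1)m+d&&\text{if }x\notin P'.
\end{alignat*}
Since $\nu(P')=0$ and $\mu_P(P')\geq 1-1/(2d+2)$, we get
\[
  \sum_{i,k}\bigl(\mu_P(C_{i,k})-\nu(C_{i,k})\bigr)=\int\kappa\,d\mu_P-\int\kappa\,d\nu\geq(d+1)\mu_P(P')-d\geq\frac12.
\]
The sum has $(d+1)(2m+1)\leq 3(d+1)m$ terms. So, one of them is at least $1/(6(d+1)m)$, which exceeds~$\veps$. This proves Theorem~\ref{thm_lower}.

Taking $\nu=\mu_A$ gives the lower bound in Theorem~\ref{thm_main} for $\veps\leq 1/(7d+7)$. For larger $\veps$ it follows from $g\geq 1$.

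\section{Problems and remarks}\label{sec_remarks}

\begin{itemize}
\item Together, Theorems \ref{thm_upper} and~\ref{thm_lower} show that weights do not help. If we allow arbitrary weights and count only the distinct points, then the optimal size is still of order~$\veps^{-d}$.

\item Like the main theorem of \cite{BN}, our upper bound concerns multisets. Bukh and Nivasch also sketch how to avoid repeated points in their construction. We have not determined whether $O(\veps^{-d})$ points suffice when repetitions are forbidden. The lower bound applies in that setting as it stands.

\item We made no effort to optimize $c_d$ and $C_d$. Is $g(\veps,d)\leq(C/\veps)^d$ for an absolute constant $C$?

\item The proof of Theorem~\ref{thm_upper} solves a game in which one player ranges over all the subsets of~$P$. It would be interesting to find an approximant of optimal size in time polynomial in $\abs{P}$ and~$1/\veps$.

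\item The bound $O(\veps^{-d})$ holds in particular for points in convex position and for the orientation-homogeneous sequences studied in \cite{BN}. The set of Section~\ref{sec_lower} is of a very different nature, and the right exponent for these special classes remains open.
\end{itemize}

\begin{thebibliography}{ABFK92}

\bibitem[Ale90]{Alexander}
R.~Alexander.
Geometric methods in the study of irregularities of distribution.
\emph{Combinatorica}, 10:115--136, 1990.

\bibitem[ABFK92]{ABFK}
N.~Alon, I.~B\'ar\'any, Z.~F\"uredi, and D.~J. Kleitman.
Point selections and weak $\veps$-nets for convex hulls.
\emph{Combin. Probab. Comput.}, 1:189--200, 1992.

\bibitem[AK92]{AK}
N.~Alon and D.~J. Kleitman.
Piercing convex sets and the Hadwiger--Debrunner $(p,q)$-problem.
\emph{Adv. Math.}, 96:103--112, 1992.

\bibitem[BBZ26]{BBZ}
S.~Bhore, R.~Browne, and D.~W. Zheng.
Strong lower bounds for weak epsilon-nets.
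arXiv:2610.40982, 2026.

\bibitem[BMN11]{BMN}
B.~Bukh, J.~Matou\v{s}ek, and G.~Nivasch.
Lower bounds for weak epsilon-nets and stair-convexity.
\emph{Israel J. Math.}, 182:199--228, 2011.

\bibitem[BN17]{BN}
B.~Bukh and G.~Nivasch.
One-sided epsilon-approximants.
In \emph{A Journey Through Discrete Mathematics}. Springer, 2017.

\bibitem[CW89]{CW}
B.~Chazelle and E.~Welzl.
Quasi-optimal range searching in spaces of finite VC-dimension.
\emph{Discrete Comput. Geom.}, 4:467--489, 1989.

\bibitem[Cla95]{Clarkson}
K.~L. Clarkson.
Las Vegas algorithms for linear and integer programming when the dimension is small.
\emph{J. ACM}, 42:488--499, 1995.

\bibitem[CT06]{CT}
T.~M. Cover and J.~A. Thomas.
\emph{Elements of Information Theory}, second edition.
Wiley, 2006.

\bibitem[Eck85]{Eckhoff}
J.~Eckhoff.
An upper-bound theorem for families of convex sets.
\emph{Geom. Dedicata}, 19:217--227, 1985.

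\bibitem[GW01]{GW}
B.~G\"artner and E.~Welzl.
A simple sampling lemma: analysis and applications in geometric optimization.
\emph{Discrete Comput. Geom.}, 25:569--590, 2001.

\bibitem[GSV08]{GSV}
D.~Guo, S.~Shamai, and S.~Verd\'u.
Mutual information and conditional mean estimation in Poisson channels.
\emph{IEEE Trans. Inform. Theory}, 54:1837--1849, 2008.

\bibitem[HW87]{HW}
D.~Haussler and E.~Welzl.
$\veps$-nets and simplex range queries.
\emph{Discrete Comput. Geom.}, 2:127--151, 1987.

\bibitem[Kal84]{Kalai}
G.~Kalai.
Intersection patterns of convex sets.
\emph{Israel J. Math.}, 48:161--174, 1984.

\bibitem[Mat02]{Matousek}
J.~Matou\v{s}ek.
\emph{Lectures on Discrete Geometry}.
Springer, 2002.

\bibitem[MWW93]{MWW}
J.~Matou\v{s}ek, E.~Welzl, and L.~Wernisch.
Discrepancy and approximations for bounded VC-dimension.
\emph{Combinatorica}, 13:455--466, 1993.

\bibitem[McA99]{McAllester}
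D.~A. McAllester.
Some PAC-Bayesian theorems.
\emph{Machine Learning}, 37:355--363, 1999.

\bibitem[Rub21]{Rubin_high}
N.~Rubin.
Stronger bounds for weak epsilon-nets in higher dimensions.
In \emph{Proc. 53rd STOC}, 2021. Corrected full version: arXiv:2104.12654.

\bibitem[Rub22]{Rubin_plane}
N.~Rubin.
An improved bound for weak epsilon-nets in the plane.
\emph{J. ACM}, 69, 2022. arXiv:1808.02686.

\bibitem[Sch75]{Schmidt}
W.~M. Schmidt.
Irregularities of distribution IX.
\emph{Acta Arith.}, 27:385--396, 1975.

\bibitem[Sio58]{Sion}
M.~Sion.
On general minimax theorems.
\emph{Pacific J. Math.}, 8:171--176, 1958.

\bibitem[VC71]{VC}
V.~N. Vapnik and A.~Ya. Chervonenkis.
On the uniform convergence of relative frequencies of events to their probabilities.
\emph{Theory Probab. Appl.}, 16:264--280, 1971.

\end{thebibliography}

\end{document}
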